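# Optimal proof systems exist beyond NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every nonempty set in NP has an optimal proof system. Köbler and Messner (1998) and Messner (2000) asked whether any other set has one. We prove, without any assumption, that the answer is yes. For every superpolynomial time-constructible $t$, some set in $\mathrm{NTIME}(t)\setminus\mathrm{NP}$ has an optimal proof system. The proof relativizes. The companion question for p-optimality behaves differently: we construct an oracle relative to which the sets with p-optimal proof systems are exactly the nonempty sets in P.

## 1. Introduction

A *proof system* for a set $L$ is a polynomial-time computable function $f$ with range $L$ [CR79]. If $f(w)=x$, then $w$ is an *$f$-proof* of $x$. The system $f$ is *optimal* if for every proof system $g$ for $L$ there is a function $\pi$, with polynomially bounded output length, such that $f(\pi(w))=g(w)$ for all $w$. It is *p-optimal* if $\pi$ can always be chosen polynomial-time computable.

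Which sets have optimal proof systems? Nonempty sets in NP do, because they have polynomial-size proofs. Likewise, nonempty sets in P have p-optimal proof systems. The basic question is whether optimality ever holds for a less trivial reason:

> Is there a set outside NP with an optimal proof system? Is there a set outside P with a p-optimal proof system?

These questions are implicit in the work of Krajíček and Pudlák on tautologies [KP89]. They were raised explicitly by Köbler and Messner [KM98] and by Messner [Mes00]. The problem of determining which sets have such systems also motivates the work of Egidy, Glaßer and Herold on the Boolean hierarchy [EGH23]. The first question is Question Q1 of [EG25]. Both are recorded as open in [Egi26a], and the first again in [Egi26b].

### Previous results

All earlier positive results need an unproved hypothesis or a modified definition.

- If $\mathrm{NE}=\mathrm{coNE}$ [KP89], or even if $\mathrm{NEE}=\mathrm{coNEE}$ [KMT03], then TAUT has an optimal proof system.
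- If $\mathrm{NP}=\mathrm{coNP}$, there are arbitrarily complex sets with optimal proof systems. If $\mathrm P=\mathrm{NP}$, the same holds for p-optimal proof systems [Mes00].
- If NP does not have measure 0 in E, then some set in $\mathrm{NE}\setminus\mathrm{NP}$ has an optimal proof system [CFM14].
- Optimal proof systems exist if they may use one bit of advice [CK07, BKM11].

On the negative side, for every non-polynomial time-constructible $t$, some set in $\mathrm{coNTIME}(t)$ has no optimal proof system [Mes99]. Egidy and Glaßer [EG25] constructed two oracles. Relative to the first, no set in $\mathrm{PSPACE}\setminus\mathrm{NP}$ has an optimal proof system. Relative to the second, no set outside NQP (nondeterministic quasi-polynomial time) has one.

### New results

**Theorem 1.** *There is a decidable set outside NP that has an optimal proof system. Moreover, for every time-constructible $t(n)=n^{\omega(1)}$ there is such a set in $\mathrm{NTIME}(t)$.*

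The proof relativizes. So "NQP" cannot be replaced by "NP" in the second oracle result of [EG25]. Conversely, that oracle shows that no relativizing proof can replace "NP" by "NQP" in Theorem 1.

**Theorem 2.** *For every oracle $A$ there is a sparse set $S$ such that, relative to $A\oplus S$, a nonempty set has a p-optimal proof system if and only if it is in P.*

Theorem 2 covers all sets, whatever their complexity. It shows that a positive answer to the second question needs nonrelativizing methods.

This remains true if one assumes that the polynomial hierarchy is infinite. The hierarchy is infinite relative to some oracle $A$ [Yao85], and it then stays infinite relative to $A\oplus S$ for every sparse $S$ [BBS86, LS86, BCS95].

### Outline of the proof of Theorem 1

Section 3 associates a set $L_G$ with every NP predicate $G$. To prove $x\in L_G$, one passes a sequence of increasingly expensive tests. One may stop early by presenting a proof of $x$, of comparable cost, in any proof system not yet known to be unsound. This rule gives $L_G$ an optimal proof system.

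Suppose that all the sets $L_G$ are in NP. Section 4 draws two conclusions about the advice that a nondeterministic machine needs in order to recognize unsatisfiable circuits. Tests that diagonalize give a lower bound on the advice. Tests that perform an induction give an upper bound. Each bound holds only at some input lengths, but Section 5 shows that the two are incompatible.

## 2. Conventions

Strings are binary, and $\lambda$ is the empty string. A tuple $\langle u_1,\dots,u_k\rangle$ is encoded by a nonempty string whose length is at least $\max_i|u_i|$ and at most $O(k+\sum_i|u_i|)$. Encoding and decoding take polynomial time. For a Boolean circuit $\varphi$, we write $|\varphi|$ for the length of its encoding, which is at least its number of inputs.

Let $F_1,F_2,\dots$ be a standard enumeration of deterministic Turing transducers with a separate output tape. They are not clocked and may be partial. We call $F_j$ *sound for $L$* if all its outputs lie in $L$.

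We say that $F_j$ *proves $x$ within $t$* if, on some input of length at most $t$, it halts within $t$ steps with output $x$. This implies $|x|\le t$. For a finite set $J$ of indices, put
$$T(J,t)=\{x:\text{ some }F_j\text{ with }j\in J\text{ proves }x\text{ within }t\}.$$
This set grows with $t$. The set $\{\langle J,x,1^t\rangle: x\in T(J,t)\}$ is in NP.

## 3. A family of sets with optimal proof systems

For $r\ge1$ and $n\ge2$, an *$(r,n)$-instance* is a string
$$x=\langle 1^r,1^n,z_1,\dots,z_r\rangle .$$
The strings $z_1,\dots,z_r$ are its *entries*.

A *guard* is any set $G\in\mathrm{NP}$. Given $G$, a finite set $J$ and a number $1\le i\le r$, we say that $x$ *passes test $i$* if
$$\langle J,x,i,1^{n^i}\rangle\in G .$$
Thus test $i$ may use nondeterministic time polynomial in $n^i$ and in the lengths of $J$ and $x$. The polynomial does not depend on $i$ or $r$.

**Lemma 3.** *For every guard $G$ there is a decidable set $L_G$ that has an optimal proof system and the following property.*

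*If $L_G\in\mathrm{NP}$, then there are $r\ge 1$ and $J\subseteq\{1,\dots,r\}$ such that, for all sufficiently large $n$, every $(r,n)$-instance $x$ satisfies (S) and (C) below. Here $T_0=\emptyset$, $T_i=T(J,n^i)$ for $i\ge1$, and the tests refer to $G$ and $J$.*

- **(S)** *If $1\le i\le r$ and $x\in T_i\setminus T_{i-1}$, then $x$ passes tests $1,\dots,i$.*
- **(C)** *If $|x|\le n^2$ and $x$ passes tests $1,\dots,r$, then $x\in T_r$.*

**Proof.**

*Definition of the set.* We use the classical device of discarding a machine once a bounded search has found it to be wrong.

For an index $e$, let $J_e(r,n)$ be the set of all $j\le r$ for which there is **no** string $w$ with $|w|\le\log n$ such that

- $F_j(w)$ halts within $n$ steps with some output $y$, and
- $F_e(y)$ halts within $n$ steps with output $0$.

For fixed $e$, the set $J_e(r,n)$ is computable in time polynomial in $r+n$.

Call $i\in\{1,\dots,r\}$ a *certifying level* of an $(r,n)$-instance $x$ if, with $J=J_e(r,n)$,

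1. $x$ passes tests $1,\dots,i$, and
2. $i=r$ or $x\in T(J,n^i)$.

Let $L^{(e)}$ consist of $\lambda$ and all instances that have a certifying level. Every search in this definition is bounded. So $L^{(e)}$ is decidable uniformly in $e$, whether or not $F_e$ is total. By the recursion theorem, there is an $e$ such that $F_e$ computes the characteristic function of $L^{(e)}$.

Fix this $e$, and write $L_G=L^{(e)}$ and $J(r,n)=J_e(r,n)$. The definition of $J_e$ gives two facts.

- **(J1)** If $j\le r$ and $F_j$ is sound for $L_G$, then $j\in J(r,n)$ for all $n$.
- **(J2)** For fixed $r$ and all sufficiently large $n$, the set $J(r,n)$ consists exactly of the $j\le r$ for which $F_j$ is sound for $L_G$.

*The proof system.* The set
$$R=\{\langle x,i,1^{n^i}\rangle : x\text{ is an }(r,n)\text{-instance with certifying level }i\}$$
is in NP. To verify membership, compute $J(r,n)$ and guess witnesses for at most $r\le|x|$ tests and for condition 2.

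Define $f$ as follows. On a pair consisting of $\langle x,i,1^{n^i}\rangle$ and a witness for its membership in $R$, output $x$. On every other input, output $\lambda$. Then $f$ is a proof system for $L_G$, and there is a single polynomial $q$ such that
$$x\text{ has certifying level }i\ \Longrightarrow\ x\text{ has an }f\text{-proof of length at most }q(|x|+n^i).\tag{1}$$

*Optimality.* Let $g$ be a proof system for $L_G$, computed in polynomial time by $F_j$. Let $g(w)=x$. The case $x=\lambda$ is trivial, so let $x$ be an $(r,n)$-instance.

Let $t$ be the maximum of $|w|$ and the running time of $F_j(w)$. Then $n\le|x|\le t$, and $t$ is polynomially bounded in $|w|$. Since $x\in L_G$, it has a certifying level $i_0$.

If $r<j$, then $n^{i_0}\le t^j$.

If $r\ge j$, then $j\in J(r,n)$ by (J1). Let $i_1\ge1$ be least with $n^{i_1}\ge t$. Then $n^{i_1}\le nt\le t^2$ and $x\in T(J(r,n),n^{i_1})$. If $i_1<i_0$, then $x$ passes tests $1,\dots,i_1$, so $i_1$ is also a certifying level. Hence $\min(i_0,i_1)$ is a certifying level.

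In both cases $x$ has a certifying level $i$ with $n^i\le t^{\max(j,2)}$. The index $j$ depends only on $g$. By (1), $x$ has an $f$-proof of length polynomial in $|w|$. So $f$ is optimal.

*Properties (S) and (C).* Suppose $L_G\in\mathrm{NP}$. Then there are a sound $F_j$ and an integer $a$ such that $F_j$ proves every instance $x\in L_G$ within $|x|^a$. Put $r=\max(j,2a)$, and let $J$ be the set of indices at most $r$ whose transducers are sound for $L_G$. By (J2), $J(r,n)=J$ for all large $n$. Fix such an $n$.

For (S), let $x\in T_i\setminus T_{i-1}$. By soundness $x\in L_G$, so $x$ has a certifying level $i_0$. If $i_0<i$, then $i_0\ne r$, and so $x\in T_{i_0}\subseteq T_{i-1}$, a contradiction. Hence $i_0\ge i$, and $x$ passes tests $1,\dots,i$.

For (C), if $x$ passes all tests, then $r$ is a certifying level and $x\in L_G$. So $F_j$ proves $x$ within $|x|^a\le n^{2a}\le n^r$. Since $j\in J$, we get $x\in T_r$. ∎

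## 4. Two kinds of guards

Fix an efficient universal nondeterministic machine $U$ with two inputs. This means that for every two-input nondeterministic machine $M$ there is a string $\sigma_M$ such that:

- $U(\sigma_M\alpha,\varphi)$ accepts if and only if $M(\alpha,\varphi)$ accepts;
- an accepting computation of $M(\alpha,\varphi)$ of length $t$ yields one of $U(\sigma_M\alpha,\varphi)$ of length polynomial in $t+|\alpha|+|\varphi|$.

Let $m,t\ge1$ be real numbers. A string $\pi$ is an *$(m,t)$-refuter* if the following holds for every circuit $\varphi$ with $|\varphi|\le m$.

- If $\varphi$ is unsatisfiable, then $U(\pi,\varphi)$ has an accepting computation of at most $t$ steps.
- If $\varphi$ is satisfiable, then $U(\pi,\varphi)$ has no accepting computation.

Let $\kappa(m,t)$ be the length of a shortest $(m,t)$-refuter, or $\infty$ if there is none. Directly from the definition,
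$$m'\ge m\ \text{ and }\ t'\le t\quad\Longrightarrow\quad \kappa(m',t')\ge\kappa(m,t).\tag{2}$$

### 4.1 Diagonal guards give a lower bound

**Lemma 4.** *For every integer $c\ge1$ there is a guard $D_c$ with the following property. If $L_{D_c}\in\mathrm{NP}$, then there is $b\ge1$ such that for every sufficiently large integer $n$ there is $m\in[n,n^b]$ with*
$$\kappa(m,m^c)>n .$$

**Proof.** By the Cook–Levin theorem, from $\langle J,x,1^t\rangle$ we can compute in polynomial time a circuit $\psi(J,x,t)$ that is satisfiable if and only if $x\in T(J,t)$. Fix an integer $d\ge1$ such that
$$|\psi(J,x,n^i)|\le n^{di}$$
whenever $n\ge2$, $i\ge1$, and both $x$ and the encoding of $J$ have length at most $n^2$.

Define $D_c$ by the following test on $x=\langle1^r,1^n,z_1,\dots,z_r\rangle$.

> **Test $i$.** $U(z_i,\psi(J,x,n^i))$ has an accepting computation of at most $(n^i)^{cd}$ steps.

Since $cd$ is a constant, $D_c\in\mathrm{NP}$.

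Suppose $L_{D_c}\in\mathrm{NP}$. Take $r$ and $J$ from Lemma 3, and let $n$ be large. We claim that $\kappa(n^{di},n^{cdi})>n$ for some $i\in\{1,\dots,r\}$. This proves the lemma with $b=dr$.

Suppose the claim fails. For each $i$ choose an $(n^{di},n^{cdi})$-refuter $z_i$ of length at most $n$. Let $x$ be the $(r,n)$-instance with these entries. Since $r$ and $J$ are fixed and $n$ is large, both $x$ and the encoding of $J$ have length at most $n^2$. So $z_i$ is correct on $\psi(J,x,n^i)$, which means that
$$x\text{ passes test }i\iff x\notin T_i\qquad(1\le i\le r).\tag{3}$$

If $x\in T_r$, take the least $i$ with $x\in T_i$. By (S), $x$ passes test $i$, contradicting (3).

If $x\notin T_r$, then $x$ lies in no $T_i$ with $i\le r$. By (3) it passes all tests, and (C) gives $x\in T_r$. This is again a contradiction. ∎

### 4.2 An induction guard gives an upper bound

The next proof uses a maximal sequence as advice, in the spirit of Kadin's argument for the Boolean hierarchy [Kad88].

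**Lemma 5.** *There is a guard $I$ with the following property. If $L_I\in\mathrm{NP}$, then there are integers $r,K\ge1$ such that for every sufficiently large integer $n$ and all reals*
$$\log n\le m_0\le m_1\le\dots\le m_r\le n$$
*there is $i\in\{1,\dots,r\}$ with*
$$\kappa(m_i,n^K)\le K\,m_{i-1}.$$

**Proof.** Identify the assignments of a circuit $\varphi$ with $k$ inputs with the numbers $0,\dots,2^k-1$. A *claim* is a pair $\langle\varphi,v\rangle$, where $0\le v\le2^k$ is written in binary. Its length is $O(|\varphi|)$. The claim is *true* if $\varphi(u)=0$ for all $u<v$. So $\varphi$ is unsatisfiable if and only if $\langle\varphi,2^k\rangle$ is true.

Given $J$, $r$ and $n$, call a sequence $(z_1,\dots,z_i)$ with $1\le i\le r$ *covered* if $T(J,n^i)$ contains an $(r,n)$-instance whose first $i$ entries are $z_1,\dots,z_i$. The empty sequence is not covered.

A witness that the sequence is covered consists of such an instance, an index $j\in J$, and an input for $F_j$. Both strings have length at most $n^i$. The witness is checked by running $F_j$ for $n^i$ steps. Hence the following test defines a guard $I\in\mathrm{NP}$.

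> **Test $i$.** The entry $z_i$ is a claim $\langle\varphi,v\rangle$, and one of the following holds:
>
> - $v=0$;
> - $v>0$, $\varphi(v-1)=0$, and $(z_1,\dots,z_{i-1},\langle\varphi,v-1\rangle)$ is covered.

Suppose $L_I\in\mathrm{NP}$. Take $r$ and $J$ from Lemma 3. Let $n$ be large, and let $m_0,\dots,m_r$ be as in the statement.

With $J$, $r$ and $n$ fixed, test $i$ depends only on the first $i$ entries. For $0\le i\le r$, call $(z_1,\dots,z_i)$ *legal* if it passes tests $1,\dots,i$. Call it *open* if

- it is legal,
- it is not covered, and
- for each $1\le h\le i$, the circuit in the claim $z_h$ has length at most $m_h$.

The empty sequence is open. No sequence of length $r$ is open. Indeed, the corresponding instance would pass all tests and have length $O(n)\le n^2$. By (C) it would lie in $T_r$, so the sequence would be covered.

Let $p$ be an open sequence of maximum length, and write its length as $i-1$. Then $1\le i\le r$. We show that for every claim $z=\langle\varphi,v\rangle$ with $|\varphi|\le m_i$,
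$$(p,z)\text{ is covered}\iff(p,z)\text{ is legal}.\tag{4}$$

If $(p,z)$ were legal and not covered, it would be open, contradicting the choice of $p$.

Conversely, let $(p,z)$ be covered by an instance $x\in T_i$. Then $x\notin T_{i-1}$. For $i=1$ this holds because $T_0=\emptyset$, and for $i>1$ it holds because $p$ is not covered. By (S), $x$ passes tests $1,\dots,i$, so $(p,z)$ is legal. This proves (4).

Since $p$ is legal, $(p,z)$ is legal exactly when it passes test $i$. So (4) gives, for every $\varphi$ with $|\varphi|\le m_i$:

- $(p,\langle\varphi,0\rangle)$ is covered;
- for $v>0$, $(p,\langle\varphi,v\rangle)$ is covered if and only if $\varphi(v-1)=0$ and $(p,\langle\varphi,v-1\rangle)$ is covered.

By induction on $v$, the sequence $(p,\langle\varphi,v\rangle)$ is covered if and only if the claim $\langle\varphi,v\rangle$ is true. In particular, for every $\varphi$ with $k$ inputs and $|\varphi|\le m_i$,
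$$\varphi\text{ is unsatisfiable}\iff(p,\langle\varphi,2^k\rangle)\text{ is covered}.$$

Let $M$ be the nondeterministic machine that, on inputs $\alpha=\langle J,r,n,p\rangle$ and $\varphi$, guesses and checks a witness for the right-hand side. Here $n$ is written in binary. On the inputs under consideration, $M$ runs in time $n^{O(1)}$, and
$$|\sigma_M\alpha|=O(\log n+m_1+\dots+m_{i-1})=O(m_{i-1}).$$
The hidden constants depend only on $r$ and $J$. So for a suitable constant $K$, the string $\sigma_M\alpha$ is an $(m_i,n^K)$-refuter of length at most $Km_{i-1}$. ∎

## 5. Proof of Theorem 1

### 5.1 Aligning the scales

The next lemma turns the scattered lower bounds of Lemma 4 into any prescribed number of lower bounds for one common time bound.

**Lemma 6.** *Suppose $L_{D_c}\in\mathrm{NP}$ for all $c$. Then for all integers $K\ge1$ and $k\ge0$ there are reals*
$$1=\varepsilon_0>\varepsilon_1>\dots>\varepsilon_k>0\qquad\text{and}\qquad a\ge1$$
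*such that, for every sufficiently large real $X$, some integer $n\in[X,X^a]$ satisfies*
$$\kappa(n^{\varepsilon_{h-1}},n^K)>n^{2\varepsilon_h}\qquad\text{for }h=1,\dots,k.\tag{5}$$

**Proof.** Fix $K$ and use induction on $k$. For $k=0$, take $a=2$.

Suppose $\varepsilon_0,\dots,\varepsilon_k$ and $a$ work for $k$. Put $\beta=a/\varepsilon_k$ and $c=\lceil K\beta\rceil$. Let $b$ be the constant that Lemma 4 gives for $c$. Put
$$\varepsilon_{k+1}=\frac1{2b\beta}<\varepsilon_k .$$

Let $X$ be large and let $N=\lceil X\rceil$. By Lemma 4 there is $m\in[N,N^b]$ with $\kappa(m,m^c)>N$. Apply the induction hypothesis with $m^{1/\varepsilon_k}$ in place of $X$. It gives an integer $n$ that satisfies (5) for $h=1,\dots,k$, with
$$m^{1/\varepsilon_k}\le n\le m^{\beta}.$$
Then $n^{\varepsilon_k}\ge m$, $n^K\le m^c$ and $n\le N^{b\beta}$. By (2),
$$\kappa(n^{\varepsilon_k},n^K)\ \ge\ \kappa(m,m^c)\ >\ N\ \ge\ n^{1/(b\beta)}\ =\ n^{2\varepsilon_{k+1}}.$$
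This is (5) for $h=k+1$. Finally $X\le n\le X^{2b\beta}$, so $2b\beta$ serves as the new value of $a$. ∎

### 5.2 A set outside NP

By Lemma 3, each of the sets
$$L_I,\ L_{D_1},\ L_{D_2},\ \dots$$
is decidable and has an optimal proof system. Suppose that all of them are in NP.

Take $r$ and $K$ from Lemma 5, and apply Lemma 6 with this $K$ and with $k=r$. There are arbitrarily large $n$ that satisfy (5). For such an $n$, put
$$m_i=n^{\varepsilon_{r-i}}\qquad(0\le i\le r).$$
If $n$ is large enough, then $\max(K,\log n)\le m_0\le\dots\le m_r=n$. For every $i\in\{1,\dots,r\}$, inequality (5) with $h=r-i+1$ gives
$$\kappa(m_i,n^K)>m_{i-1}^2\ge K\,m_{i-1}.$$
This contradicts Lemma 5. Hence one of the sets lies outside NP, which proves the first statement of Theorem 1.

### 5.3 Arbitrarily small superpolynomial time

Let $L\notin\mathrm{NP}$ have an optimal proof system $f$, computed by a polynomial-time transducer $F$. For $x\in L$, let $\tau(x)$ be the least $s$ such that $F$ proves $x$ within $s$. Given a time-constructible $t(n)=n^{\omega(1)}$, put
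$$L'=\{\,y=1^m0x\ :\ m\ge0,\ x\in L,\ \tau(x)\le t(|y|)\,\}.$$
This set is nonempty and lies in $\mathrm{NTIME}(t)$.

Define $f'(\langle y,w\rangle)=y$ if $y=1^m0x$, $F(w)=x$, and both $|w|$ and the running time of $F(w)$ are at most $t(|y|)$. On all other inputs, $f'$ outputs a fixed member of $L'$. By time-constructibility, whether $s\le t(|y|)$ can be decided in time polynomial in $s+|y|$. So $f'$ is a proof system for $L'$.

*The system $f'$ is optimal.* Let $g'$ be a proof system for $L'$. Define $g(0w)=f(w)$, $g(\lambda)=f(\lambda)$, and $g(1w)=x$ when $g'(w)=1^m0x$. Then $g$ is a proof system for $L$.

Suppose $g'(w)=y=1^m0x$. By the optimality of $f$, the number $\tau(x)$ is polynomially bounded in $|w|$. Let $w'$ be an input of $F$ that witnesses the value $\tau(x)$. Since $\tau(x)\le t(|y|)$, the pair $\langle y,w'\rangle$ is an $f'$-proof of $y$. Its length is polynomial in $|w|$.

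*The set $L'$ is not in NP.* Otherwise the optimal system $f'$ has polynomial-size proofs. So there is $k$ with $\tau(x)\le(|y|+1)^k$ for all $y=1^m0x\in L'$.

Let $x\in L$ be long. Take the least $m$ with $y=1^m0x\in L'$, which exists because $t$ tends to infinity. If $m>0$, then
$$\tau(x)\le(|y|+1)^k\le t(|y|-1),$$
so $1^{m-1}0x\in L'$, a contradiction. Hence $m=0$ and $\tau(x)\le(|x|+2)^k$. This holds for all long $x\in L$, so $L\in\mathrm{NP}$, a contradiction.

This completes the proof of Theorem 1. ∎

Every step relativizes: give all machines access to the oracle, and allow oracle gates in circuits.

The proof does not say which of the sets in Section 5.2 lies outside NP. A standard assumption identifies one.

**Corollary 7.** *If $\mathrm{coNP}\not\subseteq\mathrm{NP}/\mathrm{poly}$, then $L_I\notin\mathrm{NP}$.*

**Proof.** If $L_I\in\mathrm{NP}$, then Lemma 5 with $m_0=\dots=m_r=n$ gives $\kappa(n,n^K)\le Kn$ for all large $n$. So circuit unsatisfiability is in $\mathrm{NP}/\mathrm{poly}$. ∎

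## 6. Proof of Theorem 2

Nonempty sets in P have p-optimal proof systems relative to every oracle, so only the converse needs proof.

We take $S=Z\oplus B$. The tally set $Z$ makes $\mathrm{BPP}=\mathrm P$. The sparse set $B$ puts every set with a p-optimal proof system into BPP. The randomized algorithm runs the proof system while pretending that an extra word is in the oracle. This idea is taken from the first oracle construction in [EG25].

### 6.1 Removing randomness

We use the standard nonuniform derandomization. By a Chernoff bound and a union bound, for each $s$ there is a list of $O(s)$ strings of length $s$ with the following property. For every $A$-oracle circuit of description length at most $s$, the fraction of listed strings that it accepts is within $1/10$ of its acceptance probability. Here a circuit reads a prefix of the appropriate length.

Encode these lists in a tally set $Z$, so that the $s$-th list is computable from $1^s$ in polynomial time with oracle $Z$.

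Let $B$ be any sparse set, and consider a BPP machine with oracle $A\oplus(Z\oplus B)$. On a fixed input, its output as a function of the random bits is computed by a polynomial-size $A$-oracle circuit, because the relevant parts of $Z$ and $B$ can be hardwired. So a majority vote over a suitable list gives the correct answer. Hence $\mathrm{BPP}=\mathrm P$ relative to $A\oplus(Z\oplus B)$.

From now on all machines have access to $A$ and $Z$. We display only the remaining oracle, and "query" means a query to that oracle.

### 6.2 Construction of $B$

Let $f_1,f_2,\dots$ enumerate the clocked polynomial-time oracle transducers. Put $h(i,x)=1^i01^{|x|}0x$. A *code word for $(i,x)$* is any string with prefix $h(i,x)$. A code word determines its pair $(i,x)$. For $\ell\ge2|h(i,x)|$, there are at least $2^{\ell/2}$ code words for $(i,x)$ of length $\ell$.

Let $C$ be a set of code words. A finite set $Q$ of strings is *$C$-closed* if the following holds:

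> For every $v\in C\cap Q$, where $v$ is a code word for $(i,x)$, there is $y$ such that $f_i^C(y)=x$ and all queries of this computation lie in $Q$.

A *support of $v$ in $C$* is a $C$-closed set that contains $v$. Finite unions of $C$-closed sets are $C$-closed. If $Q$ is $C$-closed and $C'$ agrees with $C$ on $Q$, then $Q$ is $C'$-closed.

List all of the following *requirements* on a set $C$ in one sequence.

- $\mathrm{In}(i,x)$: the string $x$ is in the range of $f_i^C$.
- $\mathrm{Diag}(i,k)$: for some $x$, the set $C$ contains a code word $u$ for $(i,x)$ with $f_i^C(f_k^C(u))\ne x$.

We construct finite sets $B_s$ and numbers $n_s$, starting with $B_1=\emptyset$ and $n_1=0$. A set $C$ of code words is *$s$-admissible* if:

- **(A1)** $C$ agrees with $B_s$ on all strings of length at most $n_s$.
- **(A2)** For each $n>n_s$, the set $C$ has at most $n^{1/s}$ words of length $n$. Each of them has a support in $C$ with at most $2^{n^{1/s}}$ elements.

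*Stage $s$.* If some finite $s$-admissible set satisfies the $s$-th requirement, let $B_{s+1}$ be such a set. Otherwise let $B_{s+1}=B_s$. Choose $n_{s+1}>n_s$ at least as large as the lengths of

- all members of $B_{s+1}$,
- all strings in a chosen support, as in (A2), of each new member, and
- in the first case, all queries of the computations that witness the requirement.

Put $B=\bigcup_sB_s$. Later stages change nothing at lengths up to $n_{s+1}$, and the bounds in (A2) become stricter as $s$ grows. Therefore:

- **(B1)** $B$ is $s$-admissible for every $s$.
- **(B2)** If some finite $s$-admissible set satisfies the $s$-th requirement, then so does $B$.

By (B1) with $s=1$, the set $B$ is sparse, and each of its members has a support. In particular, if $B$ contains a code word for $(i,x)$, then $x$ is in the range of $f_i^B$.

### 6.3 Sets with p-optimal proof systems are in BPP

Let $f_i^B$ be a p-optimal proof system for a set $L$. Define $g(0y)=f_i^B(y)$. Define $g(1u)=x$ if $u\in B$ is a code word for $(i,x)$. On all other inputs, let $g$ output $f_i^B(\lambda)$.

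Then $g$ is a proof system for $L$ relative to the oracle. By p-optimality there is $k$ such that $f_i^B(f_k^B(u))=g(1u)$ for all $u$. So $B$ does not satisfy $\mathrm{Diag}(i,k)$. Let $s_0$ be the number of this requirement. By (B2),
$$\text{no finite }s_0\text{-admissible set satisfies }\mathrm{Diag}(i,k).\tag{6}$$

Say that a code word $u$ for $(i,x)$ *works in $C$* if $f_i^C(f_k^C(u))=x$. Fix $c\ge2$ such that this computation takes at most $\ell^c$ steps whenever $\ell\ge2$ and $|u|\le\ell+1$.

Call $u$ *good* if it works in $B\cup\{u\}$. Whether or not $u$ is good, let $Q(u)$ be the set of queries of this computation relative to $B\cup\{u\}$. Goodness is decidable in polynomial time with oracle $B$. Let $\gamma(x,\ell)$ be the fraction of good words among the code words for $(i,x)$ of length $\ell$.

For each $v\in B$, fix a support in $B$ of minimum size. Let $H_\ell$ be the union of these supports over all $v\in B$ with $|v|\le\ell^c$. This set is $B$-closed. By (B1), for every $s$,
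$$|H_\ell|\le O_s(1)+\ell^{2c}\,2^{\ell^{c/s}} .$$
Consequently,
$$\text{for every }\delta>0\text{ and all sufficiently large }\ell,\quad|H_\ell|\le2^{\ell^\delta}.\tag{7}$$

**Lemma 8.** *For every $s$, the following holds for all sufficiently large $\ell$ and all $x$.*

*Let $u,u'\notin H_\ell$ be code words for $(i,x)$, possibly equal, with lengths in $\{\ell,\ell+1\}$. Suppose that $f_i^{B\cup\{u,u'\}}$ outputs $x$ on some input within $\ell^c$ steps. Then*
$$C=(B\cap H_\ell)\cup\{u,u'\}$$
*is a finite $s$-admissible set. It agrees with $B\cup\{u,u'\}$ on all strings of length at most $\ell^c$.*

**Proof.** The last statement holds because $H_\ell$ contains every member of $B$ of length at most $\ell^c$. It implies (A1) once $\ell>n_s$.

Consider the counting bound in (A2). At a length $n\in\{\ell,\ell+1\}$, apply (B1) for $s+1$. For large $\ell$, the set $C$ has at most $n^{1/(s+1)}+2\le n^{1/s}$ words of length $n$. At all other lengths, $C$ is contained in $B$.

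It remains to find small supports. Since $u,u'\notin H_\ell$, the sets $C$ and $B$ agree on $H_\ell$. So $H_\ell$ is $C$-closed, and every $v\in B$ with $n_s<|v|\le\ell^c$ keeps its chosen support. That support is small enough by (B1).

All other members of $C$ that are longer than $n_s$ have length at least $\ell$. Let $Q$ be the set of queries of the assumed computation that outputs $x$. This computation is the same relative to $C$. Every member of $C$ lies in $H_\ell\cup\{u,u'\}$, so
$$H_\ell\cup\{u,u'\}\cup Q$$
is $C$-closed and contains $C$. By (7), for large $\ell$ its size is at most $|H_\ell|+2+\ell^c\le2^{\ell^{1/s}}$. It therefore serves as a support for all the remaining members. ∎

**Lemma 9.** *There is a constant $\ell^*$ with the following property. Put $\ell_x=\max(\ell^*,2|h(i,x)|)$. Then for every $x$, one of the following holds:*

- *(a) $\gamma(x,\ell)>2/3$ for all $\ell\ge\ell_x$;*
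- *(b) $\gamma(x,\ell)<1/3$ for all $\ell\ge\ell_x$.*

**Proof.** Let $\ell\ge\ell_x$ and $\{\ell_1,\ell_2\}=\{\ell,\ell+1\}$. It suffices to show that
$$\gamma(x,\ell_1)\ge1/3\ \Longrightarrow\ \gamma(x,\ell_2)>2/3 .$$
Indeed, if (b) fails at one length, then repeated use of this implication in both directions gives (a).

Suppose the implication fails. Choose code words $u$ and $u'$ for $(i,x)$, of lengths $\ell_1$ and $\ell_2$, independently and uniformly at random. With probability at least $1/9$, the word $u$ is good and $u'$ is not. By independence, the probability that
$$u\in H_\ell\cup Q(u')\quad\text{or}\quad u'\in H_\ell\cup Q(u)$$
is at most $2(|H_\ell|+\ell^c)\,2^{-\ell/2}$. By (7), this is less than $1/9$ if $\ell^*$ is large.

So we can fix a good $u$ and a non-good $u'$, both outside $H_\ell$, such that $u'\notin Q(u)$ and $u\notin Q(u')$. In $B\cup\{u,u'\}$, the word $u$ works and $u'$ does not.

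Since $u$ works, the hypothesis of Lemma 8 holds. If $\ell^*$ is large, that lemma gives a finite $s_0$-admissible set $C$ that contains $u'$ and in which $u'$ does not work. This contradicts (6). ∎

**Lemma 10.** *Alternative (a) holds if and only if $x\in L$.*

**Proof.** Let $x\in L$. Fix a computation $f_i^B(y)=x$, with query set $Q$. Let $\ell$ be large, and let $u\notin H_\ell\cup Q$ be a code word for $(i,x)$ of length $\ell$. The fixed computation is unchanged relative to $B\cup\{u\}$. So Lemma 8 applies with $u'=u$ and $s=s_0$.

By (6), $u$ works in the resulting set $C$. Hence it works in $B\cup\{u\}$, that is, $u$ is good. By (7), it follows that $\gamma(x,\ell)\to1$ as $\ell\to\infty$. So (a) holds.

Conversely, suppose (a) holds. Let $s$ be the number of the requirement $\mathrm{In}(i,x)$. By (7), for every large $\ell$ there is a good code word $u\notin H_\ell$ for $(i,x)$ of length $\ell$. Lemma 8 with $u'=u$ gives a finite $s$-admissible set in which $u$ works. This set satisfies $\mathrm{In}(i,x)$. By (B2), so does $B$. Hence $x\in L$. ∎

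To decide whether $x\in L$, pick a random code word for $(i,x)$ of length $\ell_x=O(|x|+1)$, and accept if it is good. By Lemmas 9 and 10, this is a BPP algorithm for $L$ relative to $A\oplus(Z\oplus B)$. By Section 6.1, $L$ is in P relative to this oracle. This proves Theorem 2. ∎

## 7. What remains open

Theorem 1 does not decide whether TAUT has an optimal proof system. Its proof also does not name one specific set outside NP, except under the assumption of Corollary 7. Whether some set outside P has a p-optimal proof system remains open in the unrelativized setting, and Theorem 2 shows that a positive answer cannot relativize.
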